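\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\on}{\operatorname}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Almost prime discriminants]{Almost Prime Discriminants: Polynomials and Number Fields of Arbitrary Degree}
\author{Claude}
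\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we construct, in every degree $n$, infinitely many number fields whose discriminant is squarefree and has at most five prime factors. The best previous bound, without the squarefree condition, was $2n-3$. We do so by showing that discriminants of binary $n$-ic forms of height $H$ have level of distribution $H^{(n+1)/2-\eps}$. We also prove a strong form of Ishitsuka's conjecture on exponential sums over singular binary forms.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

In this paper we study the prime factors of discriminants of integer polynomials. The goal is to produce squarefree discriminants whose number of prime factors does not grow with the degree.

Let us fix $n\geq 3$. A folklore conjecture, recorded in~\cite{AGL}, asserts that there are infinitely many number fields of degree $n$ with prime discriminant. It is open for every such $n$, and we do not settle it. As with twin primes, one can ask instead for discriminants with few prime factors. Belabas and Fouvry~\cite{BF} obtained cubic fields with at most $7$ prime factors in the discriminant. Taniguchi and Thorne~\cite{TT2} obtained $\gg X/\log X$ cubic (resp.\ quartic) fields whose discriminant is at most $X$ in absolute value, is squarefree, and has at most $3$ (resp.\ $8$) prime factors. For binary quartic forms, Ishitsuka, Taniguchi, Thorne and Xiao~\cite{ITTX} reached $4$ prime factors.

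The case of general $n$ was considered by Anderson, Gafni, Lemke Oliver, Lowry-Duda, Shakan and Zhang~\cite{AGL}. They show that $\gg H^n/\log H$ monic polynomials of degree $n$ and height at most $H$ have a discriminant with at most $2n-3$ distinct prime factors, and they deduce the same bound for number fields. Bhargava, Shankar and Wang~\cite{BSW} construct $\gg X^{1/2+1/(n-1)}$ fields of degree $n$ with squarefree discriminant up to $X$. They point out that their error terms can be used to restrict the number of ramified primes; the bound one gets grows with $n$. In thin families one can have fewer primes at the price of high powers; see~\cite{BS,BD}. To our knowledge no bound independent of $n$ was known for squarefree discriminants.

We show that five prime factors suffice in every degree. More precisely, in Corollary~\ref{cor-fields} we obtain
\begin{equation*}
\#\left\{K\ \middle|\ \begin{gathered}[K:\bQ]=n,\ \ |d_K|\leq X,\ \ d_K\text{ is squarefree}\\ \text{and has at most $5$ prime factors}\end{gathered}\right\}\ \gg_n\ \frac{X^{\frac12+\frac1{n-1}}}{\log X}\,.
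\end{equation*}
These fields have Galois group $S_n$ and their signature can be prescribed. The number $5$ can be replaced by $4$ when $n\leq 30$ and by $3$ when $n\leq 5$. We also replace $2n-3$ by $5$ in the theorem of~\cite{AGL} on monic polynomials. In every genus we obtain infinitely many curves over $\bQ$ whose conductor is squarefree with at most five prime factors.

These statements follow from a level of distribution. Let us write $\Delta(f)$ for the discriminant of a binary $n$-ic form $f$ of height at most $H$. It has size $H^{2n-2}$. In Theorem~\ref{thm-level} we show that the condition $q\mid\Delta(f)$ has the expected density, on average over squarefree
\begin{equation*}
q\ \leq\ H^{\frac{n+1}{2}-\eps}\,.
\end{equation*}
The point is that this range exceeds the fourth root of the discriminant for every $n$.

The papers~\cite{TT2,ITTX,AGL} use Poisson summation and bounds for the Fourier transform of the discriminant locus. We proceed differently. Away from codimension two a singular polynomial has exactly one multiple root $r$, and the polynomials with a multiple root at $r$ modulo $q$ form a lattice $L(q,r)$ of index $q^2$. Such a lattice is evenly distributed in a box of side $H$ unless it has an unusually short vector $v$. If $\Delta(v)\neq0$, then $v$ lies in very few of the lattices, because $q\mid\Delta(v)$. This use of the divisor bound goes back to work on values of binary forms, for example that of Daniel~\cite{Da}. It is also close in spirit to the methods of Sprind\v{z}uk~\cite{Sp} and of Bernik, G\"otze and Kukso~\cite{BGK}, and lattices of polynomials with a prescribed root are used in~\cite{BrS}.

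The difficulty is caused by short vectors with a repeated factor $g$. They lie in too many lattices. We single out the pairs $(q,r)$ for which $r$ is a simple root of a polynomial $g$ of very small height modulo a large divisor of $q$. By translating $f$ by multiples of $g$ we show that few $f$ with $\Delta(f)\neq 0$ have a double root of this kind. The remaining short vectors can then be counted as if they were separable.

The same parametrization of the discriminant locus also controls its Fourier transform $\widehat\Phi$ over a finite field $\bF_q$. This transform was computed for $n=3,4,5$ in~\cite{TT1,ITTX,Is}. Ishitsuka~\cite{Is} conjectures that $\widehat\Phi(w)=O(q^{-(n+3)/2})$ for generic $w$ and all $n$, and announces further work on this question. We prove the bound
\begin{equation*}
\widehat\Phi(w)\ =\ O\big(q^{-(n+1+\lceil (n+1)/3\rceil)/2}\big),
\end{equation*}
which implies the conjecture and improves on it for $n\geq6$.

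Here is an outline of the paper. Section~\ref{sec-prelim} fixes notation and recalls what we need about lattices and sieves. In section~\ref{sec-reduction} we state the level of distribution and reduce it to a statement about a single double root. That statement is proved in section~\ref{sec-roots}. Section~\ref{sec-fourier} treats the Fourier transform, and in section~\ref{sec-almost} we derive the results on almost prime discriminants.

\section{Preliminaries}\label{sec-prelim}

Throughout, $n\geq3$ is fixed and $H$ is large. Implied constants may depend on $n$, on the parameter $\eta$ of section~\ref{sec-reduction}, and on an arbitrarily small $\eps>0$ whose value may change from line to line. We write $\omega(m)$ for the number of distinct primes dividing $m$. We make frequent use of the divisor bound: for fixed $C$ we have $C^{\omega(m)}\ll H^\eps$ if $0<|m|\leq H^{O(1)}$. Outside of section~\ref{sec-fourier} the letters $q,a,b$ denote positive squarefree integers.

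\subsection{Two families of polynomials}

Let $V_d\subset\bZ[x]$ be the group of polynomials of degree at most $d$. The height $\|f\|$ is the largest absolute value of a coefficient of $f$. We treat two families at the same time:
\begin{align*}
&\text{the general case:}&&\cF=V_n,&&d=n;\\
&\text{the monic case:}&&\cF=x^n+V_{n-1},&&d=n-1.
\end{align*}
Thus $\cF$ is a coset of $V_d$. We set $N=d+1$ and identify both $\cF$ and $V_d$ with $\bZ^N$ by means of the coefficients of $1,x,\dots,x^d$. Let $\cF(H)=\{f\in\cF\mid\|f\|\leq H\}$.

We identify $f\in\cF$ with the binary form $y^nf(x/y)$ and write $\Delta(f)$ for the discriminant of this form. On $\cF(H)$ we have $\Delta(f)\ll H^{2n-2}$. A prime $p$ divides $\Delta(f)$ if and only if the reduction of the form is zero or has a multiple root in $\bP^1(\overline\bF_p)$. There are $p^j-p^{j-1}$ squarefree monic polynomials of degree $j\geq2$ over $\bF_p$. Hence the density of the condition $p\mid\Delta(f)$ is
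\begin{equation}\label{rho}
\rho(p)=\frac1p+\frac1{p^2}-\frac1{p^3}\ \ \text{(general case)},\qquad \rho(p)=\frac1p\ \ \text{(monic case)}.
\end{equation}
We extend $\rho$ multiplicatively to squarefree integers.

Recall Gelfond's inequality: if $g_1\cdots g_s$ has degree at most $j$, then
\begin{equation}\label{gelfond}
\|g_1\|\cdots\|g_s\|\ \leq\ e^j\,\|g_1\cdots g_s\|.
\end{equation}
It implies the classical bound
\begin{equation}\label{reducible}
\#\{f\in\cF(H)\mid f\text{ is not irreducible of degree $n$ over }\bQ\}\ \ll\ H^{N-1}\log H.
\end{equation}
Indeed, in the general case there are $O(G^{k+1}(H/G)^{n-k+1})=O(H^n)$ polynomials with a factor of degree $k\in[1,n-1]$ and height in $[G,2G)$. In the monic case both exponents drop by one.

\subsection{Lattice points}

For a lattice $L\subset\bZ^N$ of finite index $\det L$ we write $\lambda_1\leq\dots\leq\lambda_N$ for its successive minima with respect to $\|\cdot\|$. By Minkowski's second theorem
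\begin{equation}\label{minkowski}
\lambda_1\cdots\lambda_N\ \leq\ \det L\ \ll\ \lambda_1\cdots\lambda_N.
\end{equation}

\begin{lemma}\label{lem-lattice}
Let $C\subset\cF$ be a coset of $L$.

{\rm (i)} We have $\#(C\cap\cF(H))\ll\prod_{i}(1+H/\lambda_i)$.

{\rm (ii)} If $\lambda_N\leq H$ and $\Omega\subset[-1,1]^N$ is compact and convex, then
\begin{equation*}
\#\{f\in C\cap H\Omega\mid\Delta(f)\neq0\}=\frac{H^N}{\det L}\Big(\on{vol}\Omega+O\big(\lambda_N/H\big)\Big).
\end{equation*}
\end{lemma}
\begin{proof}
A reduced basis $v_1,\dots,v_N$ of $L$ satisfies $\|\sum t_iv_i\|\asymp\max|t_i|\lambda_i$ for all real $t_i$. We use it to identify $C$ with $\bZ^N$. The cube $[-H,H]^N$ then lies in a box with sides $O(H/\lambda_i)$, and (i) follows. Suppose that $\lambda_N\leq H$. By Davenport's lemma~\cite{Dav} the number of integer points in a convex subset of this box differs from its volume by $O(\prod_{i<N}H/\lambda_i)$. The same quantity bounds the number of integer zeros in the box of a non-zero polynomial of bounded degree. Now (ii) follows from~\eqref{minkowski}.
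\end{proof}

\subsection{The geometric sieve}

We use the following form of the Ekedahl--Bhargava sieve~\cite{Bh}.

\begin{lemma}\label{lem-geometric}
Let $\cZ\subset\mathbb A^N_\bZ$ be a fixed closed subscheme such that $\cZ_\bQ$ has codimension at least two, and let $1\leq B\leq H$. There are $O(H^{N+\eps}/B)$ elements $f\in\cF(H)$ for which some $b>B$ satisfies $f\bmod p\in\cZ(\bF_p)$ for all $p\mid b$.
\end{lemma}
\begin{proof}
The ideal of $\cZ$ contains non-constant $P_1,P_2\in\bZ[t_1,\dots,t_N]$ which are coprime over $\bQ$. After a unimodular change of variables the leading coefficient of $P_1$ with respect to $t_N$ is a constant. The resultant $P_3(t_1,\dots,t_{N-1})$ of $P_1$ and $P_2$ with respect to $t_N$ is non-zero and lies in the ideal. There are $O(H^{N-1})$ points with $P_3=0$. If we fix $t_1,\dots,t_{N-1}$ with $P_3\neq0$, then $b\mid P_3$ leaves $O(H^\eps)$ choices of $b$. For each of them the congruence $P_1\equiv0\bmod b$ leaves $O(H^\eps(1+H/B))$ choices of $t_N$.
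\end{proof}

\subsection{The weighted sieve}

Let $\sigma$ be a fixed multiplicative function with $0\leq\sigma(p)<1$ and $\sigma(p)=1/p+O(p^{-2})$. Then $\Pi(z)=\prod_{p<z}(1-\sigma(p))$ is asymptotic to a positive multiple of $1/\log z$. Consider a finite multiset $\cM$ of positive integers and a number $A>0$, and write
\begin{equation*}
\#\{m\in\cM\mid q\text{ divides }m\}=\sigma(q)A+\mathsf r_q.
\end{equation*}
Let $S(\cM,z)$ be the number of $m\in\cM$ with no prime factor below $z$. The linear sieve~\cite[Chapters 11 and 12]{FI} states that, for fixed $s_0>0$ and $z\to\infty$,
\begin{equation}\label{linear}
\begin{aligned}
S(\cM,z)&\leq A\,\Pi(z)\big(2e^\gamma/s+o(1)\big)+E(s)\qquad(s_0\leq s\leq3),\\
S(\cM,z)&\geq A\,\Pi(z)\big(\tfrac12e^\gamma\log3-o(1)\big)-E(4).
\end{aligned}
\end{equation}
Here $E(s)$ is the sum of $|\mathsf r_q|$ over those $q\leq z^s$ whose prime factors are all below $z$. For an integer $\nu\geq2$ we set
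\begin{equation*}
\Lambda_\nu=\frac{\log\big(\frac34(3^\nu+1)\big)}{\log3}\,;\qquad \Lambda_3=2.771\ldots,\quad\Lambda_4=3.749\ldots,\quad\Lambda_5=4.741\ldots.
\end{equation*}
The next lemma is due to Richert~\cite{Ri}. We recall the short proof.

\begin{lemma}\label{lem-richert}
Fix $0<\Lambda<\Lambda_\nu$. Suppose that, as $Q\to\infty$, all elements of $\cM$ are at most $Q^\Lambda$ and $\sum_{q\leq Q}|\mathsf r_q|=o(A/\log Q)$. Then $\gg A/\log Q$ elements $m\in\cM$ have no prime factor below $Q^{1/4}$ and satisfy $\omega(m)\leq\nu$.
\end{lemma}
\begin{proof}
Put $z=Q^{1/4}$, $\beta=1/(1+3^{-\nu})$, $y=Q^\beta$ and $\alpha=\nu+1-\Lambda/\beta$. To each $m\in\cM$ with no prime factor below $z$ we attach the weight
\begin{equation*}
\alpha-\sum_{p\mid m,\ p<y}\Big(1-\frac{\log p}{\log y}\Big)\ \leq\ \alpha-\omega(m)+\frac{\log m}{\log y}\ \leq\ \nu+1-\omega(m).
\end{equation*}
We apply the lower bound in~\eqref{linear} to $\cM$. For each prime $p=Q^\tau\in[z,y)$ we apply the upper bound, with $s=4(1-\tau)$, to the multiples of $p$ in $\cM$. Each remainder $\mathsf r_q$ occurs at most once. Thus the sum of the weights is at least
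\begin{equation*}
\frac{e^\gamma}2A\,\Pi(z)\Big(\alpha\log3-\int_{1/4}^\beta\frac{1-\tau/\beta}{\tau(1-\tau)}\,d\tau-o(1)\Big).
\end{equation*}
The integral equals $(\nu+1-\Lambda_\nu/\beta)\log3$, so this is $\gg A/\log Q$. The weights are at most $\alpha$, and they are positive only if $\omega(m)\leq\nu$.
\end{proof}

\section{Reduction to a single double root}\label{sec-reduction}

In this section we state our two distribution theorems and explain how the first follows from the second. We fix $0<\eta<1$ and set
\begin{equation}\label{parameters}
Y=H^{1-\eta},\qquad Q=Y^{N/2},\qquad R=H^{\eta/(2N)}.
\end{equation}
Let $\Omega\subset[-1,1]^N$ be compact and convex, let $M$ be a positive integer, and let $f_0\in\cF$. We consider the set
\begin{equation*}
\cS=\{f\in\cF\cap H\Omega\mid f\equiv f_0\bmod M,\ \Delta(f)\neq0\},
\end{equation*}
whose expected size is $A=(H/M)^N\on{vol}\Omega$.

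\begin{theorem}\label{thm-level}
There is $\delta=\delta(n,\eta)>0$ such that, for fixed $M$,
\begin{equation*}
\sum_{\substack{q\leq Q\\(q,M)=1}}\Big|\#\{f\in\cS\mid q\text{ divides }\Delta(f)\}-\rho(q)A\Big|\ \ll_M\ H^{N-\delta}.
\end{equation*}
\end{theorem}

For $r\in\bZ/q\bZ$ let us write
\begin{equation*}
\cF(q,r)=\{f\in\cF\mid f(r)\equiv f'(r)\equiv0\bmod q\}.
\end{equation*}

\begin{theorem}\label{thm-roots}
Uniformly in $\Omega$, $f_0$ and $M\leq H^{\eta/4}$ we have
\begin{equation*}
\sum_{\substack{q\leq Q\\(q,M)=1}}\ \sum_{r\bmod q}\Big|\#\big(\cS\cap\cF(q,r)\big)-\frac{A}{q^2}\Big|\ \ll\ H^{N+\eps}R^{-1/2}.
\end{equation*}
\end{theorem}

\begin{remark}
The exponent $N/2$ is best possible in Theorem~\ref{thm-roots}. For $q>2A^{1/2}$ every term is at least $A/q^2$, so the moduli between $2A^{1/2}$ and $4A^{1/2}$ contribute $\gg_M A$.
\end{remark}

Theorem~\ref{thm-roots} is proved in section~\ref{sec-roots}. To compare the two theorems, let $\Phi_q$ be the characteristic function of the condition $q\mid\Delta(f)$, and let
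\begin{equation*}
\Psi_q(f)=\#\{r\bmod q\mid f\in\cF(q,r)\},\qquad\Xi_q=\prod_{p\mid q}(\Phi_p-\Psi_p).
\end{equation*}
These functions are multiplicative in $q$ and depend only on $f\bmod q$. Note that $|\Xi_q|\leq q$. The mean value of $\Psi_q$ is $1/q$. By~\eqref{rho} the mean value $\xi(q)$ of $\Xi_q$ satisfies $0\leq\xi(q)\leq q^{-2}$. We have
\begin{equation}\label{convolution}
\Phi_q=\sum_{ab=q}\Psi_a\Xi_b,\qquad\rho(q)=\sum_{ab=q}\frac{\xi(b)}a\,.
\end{equation}

\begin{lemma}\label{lem-weights}
Let $\cE\subset\cF(H)$ be a set on which $\Delta$ does not vanish. Then
\begin{equation*}
\sum_{f\in\cE}\ \sum_{(a,b)=1}\Psi_a(f)\,|\Xi_b(f)|\ \ll\ H^{N/2+\eps}(\#\cE)^{1/2}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $c(f)$ be the greatest common divisor of the coefficients of $f$. We have $\Psi_p(f)=p$ if $p\mid c(f)$ and $\Psi_p(f)\leq n$ otherwise. If $p\nmid\Delta(f)$, then $\Psi_p(f)=\Xi_p(f)=0$. Hence the inner sum is at most
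\begin{equation*}
\prod_{p\mid\Delta(f)}\big(2+2\Psi_p(f)\big)\ \ll\ H^\eps c(f).
\end{equation*}
In the monic case $c(f)=1$. In the general case $N\geq4$, and the sum of $c(f)^2$ over the non-zero $f\in\cF(H)$ is $\ll\sum_cc^2(H/c)^N\ll H^N$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-level}]
By~\eqref{convolution} it suffices to bound
\begin{equation}\label{ab-sum}
\sum_{a,b}\Big|\sum_{f\in\cS}\Psi_a(f)\Xi_b(f)-\frac{\xi(b)}aA\Big|,
\end{equation}
where $ab\leq Q$ and $a,b,M$ are pairwise coprime. Let $B=R^{1/(4N+8)}$.

Suppose first that $b\leq B$. We split $\cS$ into $b^N$ classes modulo $Mb$. On each class $\Xi_b$ is constant, and the expected size of each class is $A/b^N$. As $Mb\leq H^{\eta/4}$ for large $H$, Theorem~\ref{thm-roots} applies to each class and takes care of the sum over $a$. These terms therefore contribute $\ll B^{N+2}H^{N+\eps}R^{-1/2}=H^{N+\eps}R^{-1/4}$ to~\eqref{ab-sum}.

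Suppose now that $b>B$. The terms $\xi(b)A/a$ contribute $O(H^{N+\eps}/B)$. Consider the binary $n$-ic forms which are divisible by $y^2$ or by the square of a quadratic form. The latter make up the cone over the image of the morphism $\bP^2\times\bP^{n-4}\to\bP^n$, $(g,h)\mapsto g^2h$, and are absent if $n=3$. In both families we obtain in this way a closed subscheme $\cZ\subset\mathbb A^N_\bZ$ whose generic fiber has codimension at least two. If $f\bmod p\notin\cZ(\bF_p)$, then the reduction of $f$ is non-zero and has at most one multiple root. Such a root is finite and, being unique, lies in $\bF_p$. Thus $\Xi_p(f)=0$. By Lemma~\ref{lem-geometric} there are $O(H^{N+\eps}/B)$ elements $f\in\cS$ with $\Xi_b(f)\neq0$ for some $b>B$. By Lemma~\ref{lem-weights} they contribute $O(H^{N+\eps}B^{-1/2})$.
\end{proof}

\section{Equidistribution of double roots}\label{sec-roots}

In this section we prove Theorem~\ref{thm-roots}. We keep the parameters~\eqref{parameters}. By a {\em pair} $(q,r)$ we mean a squarefree $q\leq Q$ together with a class $r\bmod q$. To a pair we associate the lattice
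\begin{equation*}
L(q,r)=\{v\in V_d\mid v(r)\equiv v'(r)\equiv0\bmod q\}.
\end{equation*}
It has index $q^2$ in $V_d$, and $\cF(q,r)$ is one of its cosets. We write $\lambda_i(q,r)$ for its successive minima. By~\eqref{minkowski} we have
\begin{equation}\label{first-minimum}
\lambda_1(q,r)\ \leq\ q^{2/N}\ \leq\ Y.
\end{equation}

\subsection{Special pairs}

\begin{definition}
A polynomial $g\in\bZ[x]$ is {\em small} if it is primitive and irreducible, its degree $k$ satisfies $1\leq k\leq d/2$, and $\|g\|^2\leq e^dY$. A pair $(q,r)$ is {\em special} if there are a small $g$, of degree $k$, and a divisor $m$ of $q$ such that
\begin{equation}\label{special}
g(r)\equiv0\bmod m,\qquad(g'(r),m)=1,\qquad m>R\,\|g\|^{2k}.
\end{equation}
\end{definition}

Note that a primitive $g$ of degree $k$ has at most $k^{\omega(m)}$ roots modulo a squarefree $m$. There are $O(G^k)$ polynomials of degree $k$ and height exactly $G$, so that
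\begin{equation}\label{sum-g}
\sum_{g\text{ small}}\|g\|^{-\deg g-1}\ \ll\ \log H.
\end{equation}

\begin{lemma}\label{lem-mass}
The sum of $q^{-2}$ over all special pairs $(q,r)$ is $O(H^\eps/R)$.
\end{lemma}
\begin{proof}
Fix a small $g$ of degree $k$ and write $q=ma$ with $m$ as in~\eqref{special}. Given $m$ and $a$ there are $O(H^\eps a)$ choices of $r$. Thus $g$ contributes
\begin{equation*}
\ll\ H^\eps\sum_{a\leq Q}\frac1a\sum_{m>R\|g\|^{2k}}\frac1{m^2}\ \ll\ \frac{H^\eps}{R\,\|g\|^{2k}}\,.
\end{equation*}
As $2k\geq k+1$, we can sum over $g$ by~\eqref{sum-g}.
\end{proof}

The main step is to show that special pairs are also rare among the double roots that actually occur.

\begin{prop}\label{prop-special}
There are $O(H^{N+\eps}/R)$ polynomials $f\in\cF(H)$ which lie in $\cF(q,r)$ for some special pair $(q,r)$.
\end{prop}
\begin{proof}
By~\eqref{reducible} we can discard the $f$ which are divisible by a small polynomial. Fix a small $g$ of degree $k$ and height $G$. Let $\cE_g$ be the set of $f\in\cF(H)$ with $g\nmid f$ which lie in $\cF(m,r)$ for some pair $(m,r)$ satisfying~\eqref{special}. In view of~\eqref{sum-g} it suffices to show that
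\begin{equation}\label{Eg}
\#\cE_g\ \ll\ \frac{H^{N+\eps}}{G^{k+1}R}\,.
\end{equation}

Let $U=GR^{1/k}/(2\cdot d!)$. As $H$ is large we have $U\geq G$. There are at least $U^{k+1}$ polynomials $h\in V_k$ with $\|h\|\leq U$, and at most $2U/G+1\leq3U/G$ of them lie in any one coset of $\bZ g$. We choose one of them from each coset that occurs. This gives a set $\Sigma$ with
\begin{equation}\label{Sigma}
\#\Sigma\ \geq\ U^kG/3\ \gg\ G^{k+1}R.
\end{equation}

We claim that if $(m,r)$ satisfies~\eqref{special}, then the map $h\mapsto h(r)\bmod m$ is injective on $\Sigma$. Let $h$ be the difference of two distinct elements of $\Sigma$. Since $g$ is primitive and irreducible of degree $k$ and $h\in V_k\setminus\bZ g$, the polynomials $g$ and $h$ are coprime over $\bQ$. Hence their $2k\times2k$ Sylvester determinant is non-zero. Its absolute value is at most
\begin{equation*}
(2k)!\,G^k(2U)^k\ \leq\ G^{2k}R\ <\ m.
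\end{equation*}
If $h(r)\equiv0\bmod m$, then $r$ is a common root of $g$ and $h$ modulo $m$, so $m$ divides the determinant. This is impossible, and the claim is proved.

Let us now consider the map
\begin{equation*}
\cE_g\times\Sigma\to\cF,\qquad(f,h)\mapsto F=f+gh.
\end{equation*}
It takes values in $\cF$ because $2k\leq d$. We have $\|gh\|\ll G^2R\ll YR\leq H$, so its image has $O(H^N)$ elements. Fix $F$ in the image. Let $(f,h)$ be a preimage, and let $(m,r)$ be a pair as in the definition of $\cE_g$ for this $f$. As $g\nmid F$, the resultant of $g$ and $F$ is a non-zero integer of size $H^{O(1)}$. It is divisible by $m$, because $g(r)\equiv F(r)\equiv0\bmod m$. Thus $F$ determines $(m,r)$ up to $O(H^\eps)$ choices. Moreover,
\begin{equation*}
F'(r)=f'(r)+g(r)h'(r)+g'(r)h(r)\equiv g'(r)h(r)\bmod m.
\end{equation*}
Since $g'(r)$ is invertible modulo $m$, the triple $(F,m,r)$ determines $h(r)\bmod m$. By the claim it determines $h$, and hence $f$. So the fibers of our map have $O(H^\eps)$ elements and $\#\cE_g\cdot\#\Sigma\ll H^{N+\eps}$. Together with~\eqref{Sigma} this gives~\eqref{Eg}.
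\end{proof}

\subsection{Lattices with a short vector}

\begin{prop}\label{prop-short}
Let $1\leq Z\leq Y$. There are $O(H^\eps R^{d/2}Z^N)$ pairs $(q,r)$ which are not special and satisfy $\lambda_1(q,r)\leq Z$.
\end{prop}
\begin{proof}
Fix $v\in V_d$ with $0<\|v\|\leq Z$. We first count the non-special pairs with $v\in L(q,r)$. Let us write
\begin{equation*}
v=c\,u\,g_1^{e_1}\cdots g_s^{e_s},\qquad e_i\geq2,
\end{equation*}
where $c\in\bZ$, $u$ is primitive, $g_i$ is primitive and irreducible of degree $k_i\geq1$, and $w=ug_1\cdots g_s$ has no repeated factor. We have $s\leq d/2$, and by~\eqref{gelfond}
\begin{equation}\label{heights}
|c|\,\|u\|\prod_i\|g_i\|^2\ \leq\ e^dZ.
\end{equation}
In particular, the $g_i$ are small. Let $D$ be the resultant of $w$ and $w'$, with $D=1$ if $w$ is constant. Then $0<|cD|\leq H^{O(1)}$.

Suppose that $v\in L(q,r)$, and let $p\mid q$ be a prime with $p\nmid cD$. Then $r$ is a root of $w$ modulo $p$, and it is a simple root as $p\nmid D$. So $r$ is a root of exactly one of $u,g_1,\dots,g_s$ modulo $p$, and it is a simple root of that factor. The factor cannot be $u$, since $v'(r)\equiv0\bmod p$. We conclude that
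\begin{equation*}
q=q_0m_1\cdots m_s,\qquad q_0\mid cD,\qquad g_i(r)\equiv0\bmod m_i,\qquad(g_i'(r),m_i)=1.
\end{equation*}
There are $O(H^\eps)$ choices of $q_0$. For $p\mid q_0$ there are $p$ choices of $r\bmod p$ if $p\mid c$, and at most $d$ choices otherwise. If $(q,r)$ is not special, then $m_i\leq R\|g_i\|^{2k_i}$, and for each $m_i$ there are $O(H^\eps)$ choices of $r\bmod m_i$. Thus the number of non-special pairs with $v\in L(q,r)$ is
\begin{equation}\label{per-vector}
\ll\ H^\eps R^{d/2}\,|c|\prod_i\|g_i\|^{2k_i}.
\end{equation}

We now sum over $v$. Fix $s$, the $k_i$ and the $e_i$, and confine $|c|$, $\|u\|$, $\|g_i\|$ to dyadic intervals with left endpoints $Z_c,Z_u,Z_i\geq1$. There are $O(H^\eps)$ ways to do so. For each of them there are $O(Z_cZ_u^N\prod_iZ_i^{k_i+1})$ vectors $v$. We have $2\leq N$ and $3k_i+1\leq2N$, so by~\eqref{heights}
\begin{equation*}
Z_c^2\,Z_u^N\prod_iZ_i^{3k_i+1}\ \leq\ \Big(Z_cZ_u\prod_iZ_i^2\Big)^N\ \ll\ Z^N.
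\end{equation*}
Hence the sum of~\eqref{per-vector} over all $v$ is $O(H^\eps R^{d/2}Z^N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-roots}}

Let $T=H^{1-\eta/2}$, so that $Y/T=R^{-N}$. We divide the pairs $(q,r)$ with $(q,M)=1$ into three classes.

Suppose first that $(q,r)$ is special. By Lemma~\ref{lem-mass} the terms $A/q^2$ add up to $O(H^{N+\eps}/R)$. Let $\cE$ be the set of $f\in\cS$ which lie in $\cF(q,r)$ for some special pair. The terms $\#(\cS\cap\cF(q,r))$ add up to at most $\sum_{f\in\cE}\sum_q\Psi_q(f)$. By Proposition~\ref{prop-special} and Lemma~\ref{lem-weights} this is $O(H^{N+\eps}R^{-1/2})$.

Suppose next that $(q,r)$ is not special and that $\lambda_N(q,r)\leq T$. As $(q,M)=1$, the $f\in\cF(q,r)$ with $f\equiv f_0\bmod M$ form a coset of the lattice $M\cdot L(q,r)$. This lattice has index $M^Nq^2$, and its last minimum is at most $MT\leq H^{1-\eta/4}$. Lemma~\ref{lem-lattice}(ii) gives
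\begin{equation*}
\#\big(\cS\cap\cF(q,r)\big)-A/q^2\ \ll\ H^{N-\eta/4}q^{-2}.
\end{equation*}
These pairs contribute $O(H^{N-\eta/4}\log H)$, which is $O(H^{N+\eps}/R)$.

Suppose finally that $(q,r)$ is not special and that $\lambda_N(q,r)>T$. By Lemma~\ref{lem-lattice}(i), \eqref{minkowski} and~\eqref{first-minimum} we have
\begin{equation*}
\#\big(\cS\cap\cF(q,r)\big)+\frac A{q^2}\ \ll\ \prod_i\Big(1+\frac H{\lambda_i(q,r)}\Big)\ \ll\ \Big(\frac H{\lambda_1(q,r)}\Big)^{N-1}\frac HT\,.
\end{equation*}
Let $1\leq Z\leq Y$. By Proposition~\ref{prop-short} the pairs with $Z/2<\lambda_1(q,r)\leq Z$ contribute $O(H^{N+\eps}R^{d/2}Z/T)$. By~\eqref{first-minimum} the values $Z=Y/2^j\geq1$ cover all pairs. The total is therefore $O(H^{N+\eps}R^{d/2-N})$, which is again $O(H^{N+\eps}/R)$. This completes the proof.\qed

\section{The Fourier transform of the discriminant locus}\label{sec-fourier}

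In this section we work over a finite field and replace the lattices $L(q,r)$ by vector bundles. Nothing here is needed in section~\ref{sec-almost}.

Let $q$ now be a power of a prime $p$, and let $\psi$ be a non-trivial additive character of $\bF_q$. We write $W$ for the affine space of binary $n$-ic forms and $W^*$ for its dual. Let $\Phi$ be the characteristic function of $\{\Delta=0\}$ in $W(\bF_q)$, and let
\begin{equation*}
\widehat\Phi(w)=q^{-n-1}\sum_{f\in W(\bF_q)}\Phi(f)\,\psi(w(f)),\qquad w\in W^*(\bF_q).
\end{equation*}

\begin{theorem}\label{thm-fourier}
Let $n\geq4$ and $\kappa=\lceil(n+1)/3\rceil$. For every prime $p$ there is a dense open subset $U_p\subset W^*_{\bF_p}$ such that
\begin{equation*}
|\widehat\Phi(w)|\ \leq\ C_n\,q^{-(n+1+\kappa)/2}\qquad\text{for all powers $q$ of $p$ and all }w\in U_p(\bF_q).
\end{equation*}
The constant $C_n$ depends only on $n$. For all but finitely many $p$ the sets $U_p$ are the fibers of one open subscheme of $W^*_\bZ$.
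\end{theorem}

As $\kappa\geq2$, and as the case $n=3$ is contained in~\cite{TT1}, this proves the conjecture of~\cite{Is}.

\begin{proof}
Let $g$ run over the non-zero binary forms over $\bF_q$ up to scalars, and let $\mu$ be their M\"obius function. For $f\neq0$, M\"obius inversion gives
\begin{equation*}
\Phi(f)=-\sum_{1\leq\deg g\leq n/2,\ g^2\mid f}\mu(g).
\end{equation*}
This also holds for $f=0$, since $\sum_g\mu(g)t^{\deg g}=(1-t)(1-qt)$ and $n\geq4$. For $n=4,5$ it is the decomposition used in~\cite{ITTX,Is}. We obtain
\begin{equation}\label{phi-hat}
\widehat\Phi(w)=-\sum_{1\leq k\leq n/2}q^{-2k}\,m_k(w),
\end{equation}
where $m_k(w)$ is the sum of $\mu(g)$ over those $g$ of degree $k$ for which $w$ vanishes on all multiples of $g^2$.

Let us view $\bP^1$ as the space of linear forms up to scalars. Let $E\subset(\bP^1)^k\times W$ be the subbundle whose fiber at $(l_1,\dots,l_k)$ consists of the multiples of $(l_1\cdots l_k)^2$, and let $E^\perp\subset(\bP^1)^k\times W^*$ be its annihilator. Then $\dim E=n+1-k$ and $\dim E^\perp=3k$. The projections $\pi:E\to W$ and $\check\pi:E^\perp\to W^*$ are proper and $S_k$-invariant. We fix $\ell\neq p$ and take the components on which $S_k$ acts by the sign character:
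\begin{equation*}
P=(R\pi_*\overline\bQ_\ell)^{\on{sgn}}[n+1-k],\qquad\check P=(R\check\pi_*\overline\bQ_\ell)^{\on{sgn}}[3k].
\end{equation*}
Away from the origin $\pi$ is finite, so $P$ is perverse there. The stalk of $P$ at the origin is $\big(\bigwedge^kH^*(\bP^1)\big)[n+1-k]$. It vanishes for $k\geq3$ and lies in negative degrees for $k\leq2$. As $P$ is self-dual up to a Tate twist, it is perverse on all of $W$.

By~\cite[\S1.2--1.3]{La} the Fourier--Deligne transform preserves perversity and commutes with proper direct image along the base. It takes $\overline\bQ_{\ell,E}[\dim E]$ to $\overline\bQ_{\ell,E^\perp}[\dim E^\perp]$, up to a Tate twist. These isomorphisms are canonical, hence $S_k$-equivariant. Thus $\check P$ is a twist of the transform of $P$, and so it is perverse.

Let $U_p$ be a dense open set on which the sheaves $R^i\check\pi_*\overline\bQ_\ell$ are lisse for all $i$ and $k$. By perversity $(R^i\check\pi_*\overline\bQ_\ell)^{\on{sgn}}$ vanishes on $U_p$ unless $i=3k-n-1$. The trace of Frobenius on $H^*(\check\pi^{-1}(w))^{\on{sgn}}$ is $(-1)^km_k(w)$, as in~\cite{Sa}. Indeed, consider the functions on the fiber of $(\bP^1)^k\to\bP^k$ over $g$. Their sign component is zero if $g$ has a repeated factor. Otherwise it is a line on which Frobenius acts by the sign of its permutation of the roots, that is, by $(-1)^k\mu(g)$.

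Let $w\in U_p(\bF_q)$. We conclude that $m_k(w)=0$ for $k<\kappa$. For $k\geq\kappa$, Deligne's theorem~\cite{De} bounds $|m_k(w)|$ by $q^{(3k-n-1)/2}$ times the rank of the remaining sheaf. Now~\eqref{phi-hat} gives the estimate.

Finally, $\check\pi$ is defined over $\bZ$. Over $\bZ[1/\ell]$ the sheaves $R^i\check\pi_*\overline\bQ_\ell$ are constructible and commute with base change. So for all but finitely many $p$ the sets $U_p$ can be taken from one open subscheme, and the ranks do not depend on $p$. The finitely many other primes only affect the value of $C_n$.
\end{proof}

\begin{remark}
Suppose that the bound of Theorem~\ref{thm-fourier} held for every non-zero frequency. Poisson summation with absolute values would then reach moduli up to $Q$ only when $Q^{1+(n+1-\kappa)/2}<H^{n+1}$, which forces $Q<H^3$. This is why we count lattice points directly in section~\ref{sec-roots}.
\end{remark}

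\section{Almost prime discriminants}\label{sec-almost}

In this section we apply the weighted sieve. Let $\nu$ be the least integer with $\Lambda_\nu>4(n-1)/N$. Since $4(n-1)/N<4<\Lambda_5$, we always have $\nu\leq5$. Its values are as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
\hline
&$\nu=3$&$\nu=4$&$\nu=5$\\
\hline
general case&$3\leq n\leq5$&$6\leq n\leq30$&$n\geq31$\\
\hline
monic case&$n=3$&$4\leq n\leq15$&$n\geq16$\\
\hline
\end{tabular}
\end{center}
We fix $\Omega$, $M$ and $f_0$ as in section~\ref{sec-reduction}, with $\on{vol}\Omega>0$, and allow the constants to depend on them. Let us write $\Delta_M(f)$ for the largest positive divisor of $\Delta(f)$ which is prime to $M$. In particular, $\Delta_1=|\Delta|$.

\begin{theorem}\label{thm-almost}
{\rm (i)} In the general case there are $\gg H^{n+1}/\log H$ forms $f\in\cS$ such that $\Delta_M(f)$ is squarefree and has at most $\nu$ prime factors.

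{\rm (ii)} In the monic case there are $\gg H^n/\log H$ polynomials $f\in\cS$ such that $\Delta_M(f)$ has at most $\nu$ distinct prime factors.
\end{theorem}

In the two corollaries $\nu$ refers to the general case.

\begin{corollary}\label{cor-fields}
Fix a signature of degree $n$. For large $X$ there are $\gg X^{1/2+1/(n-1)}/\log X$ isomorphism classes of number fields $K$ of degree $n$ with this signature such that $|d_K|\leq X$ and $d_K$ is squarefree with at most $\nu\leq5$ prime factors. The Galois closure of such a field has group $S_n$ and is unramified over $\bQ(\sqrt{d_K})$ at all finite places.
\end{corollary}

\begin{corollary}\label{cor-curves}
Let $g\geq2$ and $n=2g+2$. There are infinitely many hyperelliptic curves of genus $g$ over $\bQ$ which have bad reduction at no more than $\nu\leq5$ primes, and whose bad fibers are irreducible with a single node. In particular, their conductors are squarefree with at most $\nu$ prime factors.
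\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm-almost}]
Choose $\eta<1/3$ and $\Lambda$ so that
\begin{equation*}
\frac{4(n-1)}{(1-\eta)N}\ <\ \Lambda\ <\ \Lambda_\nu.
\end{equation*}
For large $H$ we then have $|\Delta(f)|\leq Q^\Lambda$ on $\cS$. We apply Lemma~\ref{lem-richert} to the multiset of the $\Delta_M(f)$, $f\in\cS$, with $\sigma(p)=\rho(p)$ for $p\nmid M$ and $\sigma(p)=0$ for $p\mid M$. Its hypothesis on the remainders is Theorem~\ref{thm-level}. We obtain $\gg H^N/\log H$ elements $f\in\cS$ such that $\Delta_M(f)$ has at most $\nu$ distinct prime factors, none of them below $Q^{1/4}$. This proves (ii).

In the general case $N\geq4$, so $Q^{1/4}>H^{1/3}$. We use the tail estimate~\cite[Theorem 5]{BSW} with the threshold $H^{1/3}$. It shows that, for some $\delta'=\delta'(n)>0$, there are $O(H^{n+1-\delta'})$ binary $n$-ic forms of height at most $H$ whose discriminant is divisible by the square of a prime greater than $H^{1/3}$. Discarding these forms we obtain (i).
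\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-fields}]
We take $M=1$. For $\Omega$ we take a small closed ball consisting of separable real polynomials of degree $n$ with the given signature. Let $H$ be a sufficiently small multiple of $X^{1/(2n-2)}$, so that $|\Delta|\leq X$ on $\cS$. By Theorem~\ref{thm-almost} and~\eqref{reducible} there are $\gg H^{n+1}/\log H$ irreducible $f\in\cS$ whose discriminant is squarefree with at most $\nu$ prime factors.

To such an $f$ one attaches an order $\mathcal O_f$ of discriminant $\Delta(f)$ in $K=\bQ[x]/(f)$; see~\cite{BM}. As $\Delta(f)$ is squarefree, $\mathcal O_f$ is the maximal order and $d_K=\Delta(f)$. By~\cite{BEG} the irreducible forms with a given order lie in at most $2^{24n^3}$ orbits of $GL_2(\bZ)$; for $n=3$ they form one orbit, by the Delone--Faddeev correspondence. Suppose that $\gamma\in GL_2(\bZ)$ takes one element of $H\Omega$ to another. Then it takes three roots of one to three roots of the other. These triples range over a compact set of triples of distinct points which does not depend on $H$. So $\gamma$ lies in a fixed compact subset of $PGL_2(\bC)$, and there are $O(1)$ choices for it. Hence each field arises from $O(1)$ of our forms. This gives the count, since $(n+1)/(2n-2)=1/2+1/(n-1)$.

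As $d_K$ is squarefree, every non-trivial inertia group of the Galois closure at a finite place is generated by a transposition. By Minkowski's theorem the inertia groups generate the Galois group, and a transitive group generated by transpositions is $S_n$. The inertia groups meet $A_n$ trivially, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-curves}]
Let $f_0=4x^{2g+1}+1\in V_n$, and let $M\geq8$ be a power of $2$ which does not divide $\Delta(f_0)\neq0$. Let $\Omega$ be a closed ball on which $\Delta$ does not vanish. For $f$ as in Theorem~\ref{thm-almost}(i) we consider the curve
\begin{equation*}
y^2+y=(f(x)-1)/4,
\end{equation*}
completed in the weighted projective plane $\bP(1,1,g+1)$ over $\bZ$. Modulo $2$ it is the smooth curve $y^2+y=x^{2g+1}$. Over $\bZ[1/2]$ it is the curve $(2y+1)^2=f(x)$, which is smooth at the primes not dividing $\Delta_M(f)$. If $p\mid\Delta_M(f)$, then $p^2\nmid\Delta(f)$. Hence $f\bmod p$ has one double root and $2g$ simple roots in $\bP^1$, and the fiber is irreducible with a single node. Finally, the power of $2$ in $\Delta(f)$ is constant on $\cS$. Thus the conductor $\Delta_M(f)$ is $\gg H^{2n-2}$, and we obtain infinitely many curves.
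\end{proof}

\end{document}
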